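\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{{\bf R}}
\newcommand{\BZ}{{\bf Z}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}{$\diamondsuit$ \medskip}

\begin{document}
\title[The Lichnerowicz conjecture for smooth Lorentzian three-manifolds]{The Lorentzian Lichnerowicz conjecture for smooth three-manifolds, and its failure in low regularity}
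\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, smooth, three-dimensional Lorentzian manifold with essential conformal group is conformally flat. The metric need not be analytic, and the group need not be connected. We also construct a $C^{1,1/3}$ Lorentzian metric on the three-torus which admits an essential conformal transformation and is not conformally flat on any open set.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Lorentzian conformal structure} on a manifold $M$ of dimension at least three is a class $[g]$ of Lorentzian metrics that agree up to a positive function. Like projective and almost Grassmannian structures, it is an irreducible parabolic geometry. It is \emph{flat} if it is locally equivalent to Minkowski space. A group of conformal transformations is \emph{essential} if it preserves no metric in $[g]$.

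Ferrand \cite{ferrand} and Obata \cite{obata} proved that the round sphere is the only closed Riemannian manifold with essential conformal group. Much work on parabolic geometries asks how far essential symmetry forces flatness in general. The local form of this question concerns flows with a higher-order fixed point \cite{fm.normal, mn}. \v{C}ap and Melnick \cite{cm} showed that the answer depends on regularity, by constructing nonflat almost Grassmannian structures of class $C^1$ with such a flow.

The global form goes back to D'Ambra and Gromov \cite{dg}. Frances found many flat, essential, closed Lorentzian manifolds \cite{frances.ess}, and nonflat essential ones in every signature $(p,q)$ with $p,q\geq 2$ \cite{frances.pq}. What remains is the \emph{Lorentzian Lichnerowicz conjecture}: a closed Lorentzian manifold of dimension at least three with essential conformal group is conformally flat. The results closest to ours are the following.

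\begin{itemize}
\item Frances and Melnick \cite{fm.3d} proved the conjecture for real-analytic three-manifolds, assuming that the identity component of the group is essential.
\item Melnick and Pecastaing \cite{mp} proved it for real-analytic manifolds with finite fundamental group.
\item Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{dfmpz} proved that conformal vector fields on closed, nonflat, real-analytic Lorentzian manifolds are locally inessential.
\item For smooth metrics, Pecastaing \cite{pecastaing} proved the conjecture when there is an essential action of a connected simple Lie group.
\end{itemize}

In the analytic case, local symmetries extend along paths, and flatness of one open set implies flatness everywhere. Neither fact holds for smooth metrics. To our knowledge, the smooth conjecture was open in every dimension.

\subsection{Our results}

The first theorem settles the conjecture in dimension three.

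\begin{theorem}\label{main.thm}
Let $(M,g)$ be a closed, connected, three-dimensional Lorentzian manifold of class $C^\infty$ which is not conformally flat. Then $\Conf(M,[g])$ preserves a smooth metric in $[g]$. More precisely, one of the following holds:
\begin{itemize}
\item $\Conf(M,[g])$ is compact;
\item the Cotton tensor vanishes nowhere, and $\Conf(M,[g])$ is the isometry group of a locally homogeneous metric in $[g]$.
\end{itemize}
\end{theorem}

The second shows that the phenomenon found in \cite{cm} also occurs for the global conjecture.

\begin{theorem}\label{example.thm}
The three-torus carries a Lorentzian metric of class $C^{1,1/3}$ whose conformal class
\begin{itemize}
\item is real-analytic outside two embedded tori, and is not flat on any open set;
\item is invariant under a real-analytic diffeomorphism which preserves no continuous metric in the class.
\end{itemize}
\end{theorem}

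\begin{remark}
Closed Lorentzian three-manifolds with noncompact isometry group were classified by Frances \cite{frances.3d}, so the second case of Theorem \ref{main.thm} is understood. We do not prove the conjecture in higher dimensions, and we do not determine the least regularity for which Theorem \ref{main.thm} holds.
\end{remark}

The main difficulty in Theorem \ref{main.thm} is a nilpotent Cotton tensor. Such a tensor defines a foliation by null geodesics, and we study the recurrence of this foliation rather than that of the group. Section \ref{sec.coords} shows that recurrent geodesics occur only in two kinds of geometry, a deformed anti-de Sitter geometry and a pp-wave. Section \ref{sec.tori} excludes the pp-wave by means of linking numbers. Section \ref{sec.proof} completes the proof, and Section \ref{sec.example} contains the example.

Several ideas come from earlier work. Playing a finite invariant volume against a proper action is standard since \cite{dg}. The control of holonomy along contracted curves is due to Frances and Melnick \cite{frances.local, fm.normal}, and is related to Zeghib's approximate stability \cite{zeghib}. The use of energy to bound the linking of flow lines is due to Arnold \cite{arnold} and to Freedman and He \cite{fh}.

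\section{Background}

\subsection{Conventions}

A compact conformal group preserves a metric, by averaging. In Sections 2--5 we therefore assume that $(M,g)$ is as in Theorem \ref{main.thm} and has noncompact conformal group. After passing to a finite cover, $M$ is oriented and time-oriented. Let $H$ be the noncompact group of conformal transformations preserving both orientations. The invariant metrics found below do not depend on the orientations, so they descend.

Fix a future unit timelike vector field $T$. All norms, lengths and volumes refer to the Riemannian metric $g+2T^\flat\otimes T^\flat$. We write $a\lesssim b$ for $a\leq Cb$. The constant $C$ may depend on a fixed chart, but never on an element of $H$.

Let $P$ be the Schouten tensor and $Y=*d^\nabla P$ the \emph{Cotton--York tensor}. It is symmetric, trace-free and divergence-free. It is multiplied by $e^{-\omega}$ when $g$ is multiplied by $e^{2\omega}$, and it vanishes on an open set exactly when that set is flat.

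An object is \emph{natural} if both it and its domain are determined by $[g]$ and the orientations. Natural objects are $H$-invariant.

\subsection{The Cartan connection}\label{sec.cartan}

We use two standard consequences of the normal Cartan connection (see \cite[I.3]{kobayashi} and \cite[Sec 3.1]{dfmpz}).

\begin{itemize}
\item $H$ acts properly on the Cartan bundle.
\item Along any path, the $2$-jet of a local conformal vector field satisfies a linear differential equation with bounded coefficients. The logarithm of its norm is thus a Lipschitz function of arclength, and the jet converges along paths of finite length.
\end{itemize}

\begin{lemma}\label{lem.proper}
Let $O\neq\emptyset$ be an open set with an $H$-invariant Riemannian metric, $O$ itself being invariant. Then $H$ acts properly on $O$. For compact $V\subset O$, we have $\vol(\ph V)\to0$ as $\ph\to\infty$ in $H$. No invariant metric on $O$ has finite volume.
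\end{lemma}

\begin{Pf}
The Riemannian metric singles out a metric in $[g]$, the one with the same volume form, and a timelike line. These give an invariant subbundle of the Cartan bundle over $O$ with compact fiber, so the action is proper. Any divergent sequence then has a subsequence for which the sets $\ph_iV$ are pairwise disjoint. The other claims follow.
\end{Pf}

\section{Description of nilpotent Cotton tensors in coordinates}\label{sec.coords}

In this section and the next, $Y$ is nilpotent, as an endomorphism, at every point of $M$.

\subsection{Generators and Kundt charts}

Where $Y\neq0$, either
$$Y=\pm k\otimes k\quad(\text{type N})\qquad\text{or}\qquad Y=k\otimes m+m\otimes k\quad(\text{type III}),$$
with $k$ null, $k^\sharp$ future-directed, and $m$ a unit covector orthogonal to $k$. If points of type III exist, let $U$ be the set of these points and put $y=|Y^2|^{1/2}$. Otherwise let $U=\{Y\neq0\}$ and $y=|Y|$. In both cases $y$ is continuous on $M$ and $U=\{y>0\}$.

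Let $\ell$ be the multiple of $k^\sharp$ with $g(\ell,T)=-1$. Let $e$ be a unit field orthogonal to $\ell$ and $T$, and let $\ell^*$ be null and orthogonal to $e$, with $g(\ell,\ell^*)=1$.

The equation $\operatorname{div}Y=0$ shows that $\ell$ is geodesic; in type III, contract it with $k$ (compare \cite{ntc}). In dimension three this makes $\ell^\perp$ integrable. We call the integral curves of $\ell$ \emph{generators}, and the integral surfaces of $\ell^\perp$ \emph{leaves}. Functions and forms pulled back from the local space of generators are \emph{basic}.

Choose basic coordinates $u,x$ with $u$ constant on leaves. Rescale $g$ so that $dx$ has length one, and choose $v$ with $\p_v=\nabla u$ future-directed. This gives a \emph{Kundt chart}, in which
$$g=\la^2g_K,\qquad g_K=dx^2+2\,du\,(dv+A\,dx)+F\,du^2 .$$
The chart can be continued along generators. The Cotton--York tensor of $g_K$ is $c\,du^2$ in type N, and $2c\,du\,dx+c'du^2$ in type III. The equation $\operatorname{div}Y=0$ shows that $c$ is basic. We restrict $(u,x)$ so that $c$ and $1/c$ are bounded.

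Put $\rho=1/|du|$ and $\eps=|\p_v|=\la^2/\rho$. Then
\begin{equation}\label{eq.y}
y=\frac{|c|}{\rho^2\la}=\frac{|c|\,\eps^2}{\la^5}\quad(\text{type N}),\qquad
y=\frac{|c|}{\rho\la^2}=\frac{|c|\,\eps}{\la^4}\quad(\text{type III}).
\end{equation}

\begin{lemma}\label{lem.gen}
Every generator has infinite length in both directions within $U$. Along it, $\log\la$, $\log\rho$ and $\log\eps$ are Lipschitz functions of arclength, with a uniform constant. In particular $|\p_v(1/\eps)|\lesssim1$.
\end{lemma}

\begin{Pf}
The $g$-gradient of $u$ is a geodesic field, so $\log\rho$ is Lipschitz. The function $\la$ is the length of a Jacobi field modulo $\ell$. In arclength it therefore solves a second-order linear equation with bounded coefficients, and it is bounded on bounded intervals. By \eqref{eq.y}, $y$ is bounded below on such intervals, so the generator does not leave $U$. Since $y$ is bounded above, $\la$ has no zero. By Riccati comparison, a positive solution on all of $\BR$ has bounded logarithmic derivative.
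\end{Pf}

An element $\ph\in H$ carries a Kundt chart to another one with the same $c$. Write $\la_\ph,\rho_\ph,\eps_\ph$ for the resulting functions, read in the original chart, so that $\ph^*g=\la_\ph^2g_K$. Since $y\lesssim 1$,
\begin{equation}\label{eq.contract}
\eps_\ph\lesssim\la_\ph^{5/2},\quad 1/\rho_\ph\lesssim\la_\ph^{1/2}\quad(\text{type N}),\qquad \eps_\ph\lesssim\la_\ph^4\quad(\text{type III}).
\end{equation}
By Lemma \ref{lem.gen}, the generator through $q$ contains a $v$-interval around $q$ of radius $\gtrsim1/\eps_\ph(q)$, for every $\ph$. Call a generator \emph{complete} if $v$ takes all real values on it.

Suppose a compact coordinate box $V$ lies in an open set with a natural Riemannian metric. Then $\int_V\la_\ph^3\to0$ by Lemma \ref{lem.proper}. Hence there are $\ph_i\in H$ with
\begin{equation}\label{eq.ae}
\la_{\ph_i}\to0\quad\text{almost everywhere on }V .
\end{equation}
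In particular, almost every generator through $V$ is complete.

\subsection{Walker charts and wandering generators}

Define a one-form $\varpi$ along the leaves by
$$\varpi(\ell)=-g(\nabla_e\ell,e),\qquad\varpi(e)=g(\nabla_{\ell^*}\ell,e).$$
It does not depend on the frame, and it vanishes exactly when the line $\BR\ell$ is parallel. Passing to $e^{2\omega}g$ subtracts $d\omega$ from $\varpi$, so the leafwise differential $d\varpi$ is natural. For $g_K$ one finds $\varpi=\frac12A_v\,dx$, so $d\varpi=\chi\,dv\wedge dx$ with $\chi=\frac12A_{vv}$. The component $Y(\p_v,\p_v)$, which vanishes, is a nonzero multiple of $A_{vvv}$. Thus $\chi$ is basic.

Where $\chi\equiv0$, some local metric $g_W\in[g]$ has $\varpi=0$. It is unique up to a factor depending on $u$. In a Kundt chart for $g_W$ we have $A_v=0$, and we can absorb $A$ into $v$. We call the result a \emph{Walker chart}:
$$g_W=dx^2+2\,du\,dv+F\,du^2 .$$
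Its Schouten tensor has the nonzero components
$$P_{xx}=-\tfrac14F_{vv},\quad P_{uv}=\tfrac14F_{vv},\quad P_{ux}=\tfrac12F_{vx},\quad P_{uu}=\tfrac14FF_{vv}-\tfrac12F_{xx}.$$
The condition $Y(\p_v,\cdot)=0$ becomes $F_{vvv}=F_{vvx}=0$, so
$$F=\kappa(u)\,v^2+h(u,x)\,v+Q(u,x).$$
The $du\,dx$ coefficient of $Y$ is a nonzero multiple of $h_{xx}+\kappa'$. If $\kappa=h=0$, then $g_W$ is a \emph{pp-wave}, and $c$ is a nonzero multiple of $Q_{xxx}$.

Rescaling by a function of $u$ changes $P$ only by a multiple of $du^2$. So $\kappa\,dx^2$ is natural along the leaves, and where $\kappa\equiv0$, so is $h_x\,du\,dx$ modulo $du^2$.

Let $\tau$ be arclength on an integral curve of $e$, so that $dx/d\tau=1/\la$. With $\varpi$ computed for $g$,
\begin{equation}\label{eq.screen}
e(\log\la)=-\varpi(e),\qquad e(\log(\rho/\la))=O(1),\qquad\{x,\tau\}=\frac{\kappa}{2\la^2}+O(1),
\end{equation}
where $\{x,\tau\}$ is the Schwarzian derivative. The second formula is $d(du)=0$ evaluated on $(e,\ell^*)$. The third is the transformation law of $P$ evaluated on $(e,e)$. There the terms containing $\ell^*(\la)$ cancel, and the remaining ones are bounded because $g(\nabla_e\ell,e)=\ell(\log\la)$ is bounded.

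A disc $D$ transverse to $\ell$ is \emph{wandering} if the flow of $\ell$ maps $D\times\BR$ injectively into $M$.

\begin{lemma}\label{lem.wander}
Let $D$ be a wandering disc. In type III, assume that $D$ lies in an open set with a natural Riemannian metric. Then the type is N, we have $\chi=\kappa=c_x=0$ on $D$, and $\la\to0$ along almost every generator through $D$.
\end{lemma}

\begin{Pf}
Let $\tau$ be arclength on generators. The volume swept out by $D$ is $\int_D\int\rho\la\,d\tau\,dx\,du$, and it is finite. So on almost every generator $\rho\la$ is integrable, and tends to $0$ by Lemma \ref{lem.gen}.

In type III, $\rho\la^2\gtrsim1$ then forces $\la\to\infty$. Hence $dv=(\rho/\la^2)\,d\tau$ is integrable. This is impossible, since almost every generator is complete.

In type N, $\rho^2\la\gtrsim1$ gives $\la\lesssim(\rho\la)^2\to0$. Also $\eps/\la\to0$ and $\la/y=(\rho\la)^2/|c|\to0$. Now $\ell$ and $y$ are smooth functions of $Y$, homogeneous of degrees $0$ and $1$, so
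$$|\nabla\ell|+|\nabla\log y|\lesssim1/y,\qquad|\nabla^2\ell|\lesssim1/y^2 .$$
Evaluating $d\varpi$ on $(\ell,e)$ gives $|\chi|\lesssim\eps\la/y^2\to0$. As $\chi$ is basic, it vanishes on $D$, and we may use a Walker chart. Then \eqref{eq.screen} gives $|\kappa|\lesssim\la^2/y^2\to0$. Differentiating \eqref{eq.y} along $e$ gives $|c_x/c|\lesssim\la/y\to0$.
\end{Pf}

For a basic function $\La>0$, put $g_0=\La^2g_K$. The covector $k$ computed from the Cotton--York tensor of $g_0$ is $k=\psi\,du$, where
\begin{equation}\label{eq.psi}
|c|=\La\psi^2\quad(\text{type N}),\qquad|c|=\La^2\psi\quad(\text{type III}).
\end{equation}
Let $K=(\psi/\La^2)\,\p_v$ be the $g_0$-dual of $k$, and let $E$ be a $g_0$-unit field tangent to the leaves.

\begin{lemma}
The function $\chi$ vanishes on $U$.
\end{lemma}

\begin{Pf}
Where $\chi\neq0$, the condition $|d\varpi(K,E)|=1$ determines $\La$, so $g_0$ is natural. In type III, the pair $(k,m)$ then gives a natural frame. The function $\varpi(E)$, computed for $g_0$, is natural, and its derivative along $K$ is $\pm1$. So small discs in its level sets are wandering. This contradicts Lemma \ref{lem.wander}.
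\end{Pf}

From now on all charts are Walker charts. On each leaf, $x$ is well defined up to an affine change. Put
$$w=|c|^{-1/5}\quad(\text{type N}),\qquad w=|c|^{-1/4}\quad(\text{type III}).$$
On each leaf, $w$ is well defined up to a constant factor.

\subsection{Natural frames}\label{sec.frames}

Consider first the interior of the set $\{\kappa=c_x=0\}$. On a dense open part of it, there is a natural \emph{origin} $x_0(u)$ for the coordinate $x$. We define it as the zero of a nonconstant affine function of $x$.

\begin{itemize}
\item In type III, $h_{xx}$ is nonzero and constant on leaves. Use $h_x$.
\item In type N, $h_x$ is constant on leaves. Where $h_x\neq0$, the choice $\La=h_x^2/|c|$ gives a natural Walker metric. For it $\nabla k=\nu\,k\otimes k$, where $\nu$ is affine in $x$ with slope $h_x/2\psi$. Use $\nu$.
\item In type N with $h_x\equiv0$, there is a Walker metric for which $k$ is parallel, unique up to a constant. It is a pp-wave, and $P=b\,k\otimes k$ with $b$ affine and nonconstant in $x$. Use $b$.
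\end{itemize}

We now define a natural metric $g_0=\La^2g_W$ on a dense open subset of $U$:
\begin{itemize}
\item[(a)] where $\kappa\neq0$, take $\La^2=|\kappa|$;
\item[(b)] where $\kappa\equiv0$ and $c_x\neq0$, take $\La=|w_x/w|$;
\item[(c)] where $\kappa\equiv c_x\equiv0$, take $\La=1/|x-x_0|$.
\end{itemize}
For any function $B$, put $m=\La\,dx+Bk$ and define the null covector $n$ by $g_0=m^2+2kn$. Let $(L,E,K)$ be the frame dual to $(k,m,n)$. The Levi-Civita connection of $g_0$ satisfies
\begin{equation}\label{eq.nablak}
\nabla k=\zeta\,m\otimes k+\pi\,k\otimes m+\nu\,k\otimes k,
\end{equation}
where the first slot is the direction of differentiation, and
\begin{gather}
\pi=\p_x(1/\La),\qquad\zeta+\pi=\La^{-1}\p_x\log(\psi/\La^2),\label{eq.pi}\\
\nu=\psi^{-1}\bigl(\kappa v+\tfrac12h+\p_u\log(\psi/\La^2)\bigr)-(\zeta+\pi)B.\label{eq.nu}
\end{gather}
The following consequence of \eqref{eq.psi} and \eqref{eq.pi} will be used twice.

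\smallskip\noindent
$(*)$ \emph{If $\zeta+\pi=0$ and $\pi$ is constant on leaves, then on each leaf $w$ is proportional to $1/\La$, and is affine in $x$.}
\smallskip

It remains to choose $B$ naturally. In type III, $Y$ determines $m$. In type N with $\zeta+\pi\neq0$, we require $\nu=0$. In type N with $\zeta+\pi\equiv0$, both $\pi$ and $\nu$ are natural functions. Any natural function $f$ that is not constant on leaves determines $B$ on an open set: require $Ef=0$ where $Kf\neq0$, and $Lf=0$ where $Kf\equiv0$ and $Ef\neq0$. We apply this to $\pi$ or $\nu$ when possible.

Thus a dense open subset of $U$ splits into two parts. On the \emph{framed set} there is a natural frame, and $B$ is polynomial in $v$. This set is a union of generators. On the \emph{exceptional set} the type is N, $\zeta+\pi=0$, and $\pi,\nu$ are constant on leaves.

On the exceptional set, $K\nu=0$ gives $\kappa=0$. Statement $(*)$ rules out case (c), where $w$ is constant on leaves and $\La$ is not. So on the exceptional set
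\begin{equation}\label{eq.ads}
\kappa=0,\qquad w_{xx}=0,\qquad w_x\neq0 .
\end{equation}

\subsection{Recurrent generators}

If an open subset of the framed set contains no wandering disc, then all its points are nonwandering for the flow of $\ell$. By Baire's theorem, recurrent points are dense in it. Put $t=-KB$.

\begin{proposition}\label{prop.rec}
Let $O$ be an open subset of the framed set in which recurrent points are dense. Where $t\neq0$ in $O$, \eqref{eq.ads} holds. Where $t\equiv0$ in $O$, the type is N, $B$ is basic, and $g_W$ is a pp-wave in suitable coordinates.
\end{proposition}

\begin{Pf}
Call \emph{invariants} the structure functions of the natural frame and their iterated derivatives along the frame. An invariant $f$ is polynomial in $v$, so it has a finite or infinite limit at the forward end of each generator. On a recurrent generator, this limit equals the value of $f$ at every point. Hence $Kf=0$ on $O$. For $f=\nu$, equation \eqref{eq.nu} gives
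\begin{equation}\label{eq.kappa}
\kappa/\La^2+(\zeta+\pi)\,t=0 .
\end{equation}
The structure equations have the form
\begin{gather*}
dk=(\zeta-\pi)\,m\wedge k,\qquad dm=-t\,n\wedge k+t'\,m\wedge k,\\
dn\equiv-\beta\,n\wedge m\pmod k .
\end{gather*}

Suppose $t\neq0$. Then $[K,L]\equiv tE$ modulo $K$. Since $Lf$ is an invariant whenever $f$ is, $Ef=0$. So all invariants are constant on leaves. Now $d(dm)=0$ gives $t(\beta+\zeta-\pi)=0$. Evaluating $\mathcal L_Kg_0$ on $(E,L)$ by means of \eqref{eq.nablak} gives $\beta+t=-(\zeta+\pi)$. Together these yield $\pi=-t/2\neq0$, so $\La$ is not constant on leaves. But $\kappa$ is constant on leaves, and so is $\kappa/\La^2$ by \eqref{eq.kappa}. Hence $\kappa=0$ and $\zeta+\pi=0$, and $(*)$ gives \eqref{eq.ads}.

Suppose $t\equiv0$. Then $B$ is basic, and $\kappa=0$ by \eqref{eq.kappa}. The form $n$ equals $(\La^2/\psi)(dv+\frac12F\,du)$ plus a basic form. So the coefficient of $m\wedge k$ in $dn$ is $(\La/2\psi^2)\,h_x\,v$ plus a basic function. This coefficient is an invariant, so $h_x=0$ and the type is N. A change of $u$ and $v$ makes $h=0$.
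\end{Pf}

\section{Exclusion of recurrent pp-waves}\label{sec.tori}

This section proves the following statement.

\begin{proposition}\label{prop.nopp}
In Proposition \ref{prop.rec}, $t$ does not vanish identically on any nonempty open subset of $O$.
\end{proposition}

Assume it does. Take a small square $D$ in the $(u,x)$-plane over which
$$g_W=dx^2+2\,du\,dv+Q(u,x)\,du^2 .$$
Replacing $v$ by $v-Cu$ makes $Q\geq0$. The natural frame is invariant under $\p_v$. Let $V=D\times[-v_0,v_0]$ be a small box, and fix $\ph_i$ as in \eqref{eq.ae}.

\subsection{Completeness}

We know that almost every generator through $D$ is complete. We need an open set of them.

\begin{lemma}\label{lem.complete}
There is a smaller square in $D$ all of whose generators are complete.
\end{lemma}

\begin{Pf}
For $z\in D$, let $(v_-(z),v_+(z))$ be the range of $v$ on the generator through $(z,0)$. The function $v_+$ is lower semicontinuous. The chart extends to a local diffeomorphism from $\{v_-<v<v_+\}$ to $M$. We show that $\{v_+<\infty\}$ is not dense in $D$. The same argument applies to smaller squares and to $v_-$, so this suffices.

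\smallskip
\emph{Step 1. For almost every $q\in V$ and every $R>0$, there are continuous graphs $u=\gamma(x)$, arbitrarily close to $u=u(q)$, over which $v_+>R$. Each is defined either for all $x\geq x(q)$ or for all $x\leq x(q)$ in $D$.}

Take $q$ in the interior of $V$ with $\la_i:=\la_{\ph_i}(q)\to0$. Identify $T_qM$ with $\BR^{1,2}$ by the coframe $(du,dx,dv+\frac12Q\,du)$. Use $g_W$ and this coframe at $q$, and $g$ and a bounded frame at $\ph_i(q)$. In these frames, the $2$-jet of $\ph_i$ is that of a M\"obius transformation $p_i$ fixing $0$.

We recall how developments are used (compare \cite[Secs 2, 3]{fm.normal}). If a path $\gamma$ from $q$ in $V$ has development $\eta$, then $\ph_i\gamma$ has development $p_i\eta$. Put $I=\int|du(\gamma')|$. In our coframe, the Cartan connection differs from the flat one by a bounded multiple of $du$. So if $\eta$ has bounded speed and length, then $\gamma'=\eta'+O(I)$ as long as $I\leq1$. By compactness of $M$, there is $r_0>0$ with the following property. If $p_i\eta$ has length at most $r_0$, then $\ph_i\gamma$ has comparable length, and $\la_{\ph_i}$ along $\gamma$ is comparable to the conformal factor of $p_i$ along $\eta$.

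By \eqref{eq.contract}, every vector $\xi$ tangent to $V$ satisfies
\begin{equation}\label{eq.du}
|du(\xi)|\lesssim\la_{\ph_i}^{1/2}\,|\ph_{i*}\xi| .
\end{equation}
Therefore:

\smallskip\noindent
$(**)$ \emph{If $p_i\eta$ has length at most $r_0$ and $p_i$ has conformal factor at most $\la_i$ along $\eta$, then $I\to0$.}
\smallskip

Rotate the frames in source and target so that $Dp_i(0)$ is diagonal in null coordinates $(u',x',v')$, with entries $(\sigma_i,\la_i,\la_i^2/\sigma_i)$ and $\sigma_i\geq\la_i$. By \eqref{eq.du}, $du(\p_{v'})\to0$. So the rotation in the source tends to the identity. We have $p_i=Dp_i(0)\circ s_Z$, where $Z=a\p_{v'}+b\p_{x'}+d\p_{u'}$ depends on $i$ and
$$s_Z(\xi)=\frac{\xi+\frac12\langle\xi,\xi\rangle Z}{1+\langle Z,\xi\rangle+\frac14\langle Z,Z\rangle\langle\xi,\xi\rangle}.$$
The conformal factor of $s_Z$ is the reciprocal of the denominator, and $s_Zs_{Z'}=s_{Z+Z'}$.

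First let $\eta$ be a fixed short segment of the $u'$-axis, on the side $au'\geq0$. Its image has length at most $\sigma_i/|a|$, and the conformal factor along it is at most $\la_i$. Here $I$ cannot tend to $0$. By $(**)$ we conclude that $|a|\lesssim\sigma_i$.

Next let $\eta(s)=s_{-b\p_{x'}-d\p_{u'}}(s\,\p_{x'})$. This is the parabola
$$x'=\frac{s}{1-bs/2},\qquad u'=-\frac d2\,x'^2,\qquad v'=0 .$$
Follow it on the side $bx'\geq0$ until $\gamma$ reaches $\p V$. On this side $|s|\leq|x'|$, and the conformal factor of $p_i$ is $\la_i(1+bx'/2)^{-2}\leq\la_i$. The image
$$p_i\eta(s)=\la_is\,\p_{x'}+\frac{\la_i^2a}{2\sigma_i}\,s^2\,\p_{v'}$$
has length $O(\la_i)$. By $(**)$, $u$ is almost constant on $\gamma$. Hence $d\to0$, and $\gamma$ is $C^1$-close to one half of the $x$-segment through $q$. Along $\gamma$ we have $\la_{\ph_i}\lesssim\la_i$, so $\eps_{\ph_i}\to0$ uniformly. For large $i$, the generators meeting $\gamma$ therefore have $v_+>R$. Project $\gamma$ to $D$.

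\smallskip
Let $\mathcal E=\{v\geq v_+\}$, a closed subset of $D\times\BR$. Let $\mathcal C(q)$ be the cone of points whose displacement from $q$ satisfies $\Delta u\geq0\geq\Delta v$ and $\Delta x^2\leq-2\Delta u\,\Delta v$. Since $Q\geq0$, past-directed causal curves from $q$ stay in $\mathcal C(q)$.

\smallskip
\emph{Step 2. Every $q\in\mathcal E$ over the interior of $D$ is an accumulation point of $\mathcal E\cap\mathcal C(q)$.}

Suppose not. Then a small truncated cone with tip $q$ lies, except for $q$, in the domain of the chart. Let $j$ be the norm of the $2$-jet of the conformal field $\p_v$. It is bounded on the base of the cone. The generator ending at $q$ has infinite length, so $j$ is unbounded on it near $q$. Choose points $q_i\to q$ on this generator with $j(q_{i+1})/j(q_i)\to\infty$.

Consider the past-directed causal paths of length at most $1$ in $M$ that start at the image of $q_i$. By Section \ref{sec.cartan}, $j$ stays comparable to $j(q_i)$ on their lifts to the chart. For large $i$ the lifts cannot reach the base, so the paths lift entirely. Their endpoints fill a set of volume $\gtrsim1$.

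A conformal field tangent to $\ell$ is locally unique up to a constant, and $\p_v$ is a bounded multiple of the natural field $K$, with bounded reciprocal. So a point of $M$ determines $j$ up to a bounded factor. The sets just found are therefore eventually pairwise disjoint. This contradicts $\vol M<\infty$.

\smallskip
\emph{Step 3. Suppose $v_+(u_1,x_1)\leq R$, and $\delta$ is small. Let $\gamma$ be continuous on $[x_1-\delta,x_1+\delta]$, with $u_1<\gamma<u_1+\delta^2/2R$. Then $v_+\leq R$ at some point of the graph of $\gamma$.}

Maximize $u-v$ on the compact set of points of $\mathcal E\cap\mathcal C(u_1,x_1,R)$ with $|x-x_1|\leq\delta$ and $u\leq\gamma(x)$. The cone inequality gives $|x-x_1|<\delta$ on this set. By Step 2, the maximum is attained where $u=\gamma(x)$.

\smallskip
Now suppose that $\{v_+<\infty\}$ is dense. Apply Step 3, with constant functions $\gamma$, at a point in the left third of $D$. This gives an interval of values of $u$ at each of which $v_+$ is bounded, by a fixed constant, somewhere in the left third. Do the same at a point in the right third whose $u$-coordinate lies in this interval. We obtain $R$ and two points $(u_*,x')$, $(u_*,x'')$, one in each third, with $v_+\leq R$.

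Take $q$ as in Step 1, with $x(q)$ in the middle third and $u(q)$ slightly larger than $u_*$. A graph given by Step 1 passes just above one of the two points. This contradicts Step 3.
\end{Pf}

\subsection{Closures of generators}

Shrink $D$ as in Lemma \ref{lem.complete}.

\begin{lemma}\label{lem.torus}
The framed set contains a relatively compact open set $\Sigma\times J$, where $\Sigma$ is a two-torus and $J$ an interval, in which the generators form the product foliation of a minimal foliation of $\Sigma$.
\end{lemma}

\begin{Pf}
We follow the usual argument for transversely parallelizable foliations \cite{molino}. For small $\xi\in\BR^2$, let $\theta_\xi$ be the time-one flow of $\xi_1E+\xi_2L$. In the chart, these fields commute with $\p_v$. So $\theta_\xi$ is defined along entire generators through a smaller open square $D'$, and it maps generators onto generators.

Let $z\in D'$ be recurrent. Let $\Sigma$ be the closure of its generator in the open set swept out by $D$. If the generator of $z$ passes through $\theta_\xi(z')$, then that of $z'$ passes through $\theta_{-\xi}(z)$. It follows that $\Sigma$ is minimal and that all its points are recurrent. Every point of the compact set $\Sigma\cap\overline{D'}$ thus returns to $D'$ in forward time. The return times are bounded, so $\Sigma$ is compact.

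By minimality, $\theta_\xi(z)\in\Sigma$ implies $\theta_\xi\Sigma=\Sigma$. The set of such $\xi$ is closed and is stable under small integer multiples, and the corresponding maps can be composed. As in the closed subgroup theorem, $\Sigma$ is a submanifold. The closures of nearby generators are the sets $\theta_\xi\Sigma$.

If $\dim\Sigma=3$, then all of $M$ is framed, contrary to Lemma \ref{lem.proper}. If $\dim\Sigma=1$, all nearby generators are closed. Then \eqref{eq.ae}, \eqref{eq.contract} and Lemma \ref{lem.gen} give closed null geodesics in $M$ of arbitrarily small length, which is absurd.

So $\dim\Sigma=2$. Modulo $K$, the tangent plane of $\Sigma$ is constant in the natural frame, by minimality. Hence some constant combination of $E$ and $L$ is everywhere transverse to $\Sigma$, and its flow gives the product structure. Finally, $\Sigma$ is a closed orientable surface with a nonsingular flow, so it is a torus.
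\end{Pf}

\subsection{Linking numbers}

We now finish the proof of Proposition \ref{prop.nopp}. For a bump function $f\geq0$ on $J$, put $\Theta=f\,k\wedge m$. This is a basic, hence closed, two-form with compact support in $\Sigma\times J$. Its Poincar\'e dual is the asymptotic cycle $\alpha\in H_1(\Sigma;\BR)$ of the generators, whose direction does not depend on $f$. Since the foliation is minimal, no nonzero rational linear form vanishes on $\alpha$.

Up to sign, $k\wedge m$ is the contraction of $K$ with the volume form of $g_0$. Hence $|\ph_*\Theta|\lesssim\eps_\ph/\la_\ph^3\lesssim\la_\ph^{-1/2}$. By Lemma \ref{lem.proper} and H\"older's inequality,
\begin{equation}\label{eq.energy}
\int_M|\ph_*\Theta|^{3/2}\lesssim\int_{\operatorname{supp}\Theta}\la_\ph^{9/4}\longrightarrow0\qquad\text{as }\ph\to\infty\text{ in }H .
\end{equation}

Suppose first that $\alpha$ has nonzero image in $H_1(M;\BR)$. By \eqref{eq.energy}, $\ph_*\alpha\to0$, so $H$ has infinite image in $\mathrm{GL}(H_1(M;\BZ)/\text{torsion})$. Torsion subgroups of $\mathrm{GL}(b,\BZ)$ are finite, so some $\ph$ has image of infinite order. Then $\ph_*^j\alpha\to0$ both as $j\to+\infty$ and as $j\to-\infty$. No nonzero vector behaves in this way under a linear map.

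So $\alpha$ maps to zero. The kernel of $H_1(\Sigma;\BR)\to H_1(M;\BR)$ is rational, so this map vanishes. We can thus define rational bilinear forms on $H_1(\Sigma;\BR)$ by
$$S(a,b)=\lk(a^+,b),\qquad S_\ph(a,b)=\lk(a,\ph_*b).$$
Here $a^+$ is a push-off of $a$, and $\ph$ is assumed to move $\Sigma\times J$ off itself. The skew form $S(a,b)-S(b,a)$ is the intersection form, up to sign.

Represent two cycles by exact two-forms $\Theta_1=d\vartheta$ and $\Theta_2$ with disjoint supports. Their linking number is $\int\vartheta\wedge\Theta_2$, and it is invariant under $H$. By Hodge theory and the Sobolev inequality, we can choose $\vartheta$ with $\|\vartheta\|_3\lesssim\|\Theta_1\|_{3/2}$. Hence
$$|\lk|\lesssim\|\Theta_1\|_{3/2}\,\|\Theta_2\|_{3/2}.$$
Moving both cycles by a divergent sequence and using \eqref{eq.energy} gives
$$S(\alpha,\alpha)=0,\qquad S_\ph(\alpha,\alpha)=0 .$$
For fixed $b$, the numbers $S_\ph(b,\alpha)$ and $S_\ph(\alpha,b)=\lk(\ph_*^{-1}\alpha,b)$ tend to zero as $\ph\to\infty$. Computing in a basis $(\alpha,b)$, we get
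\begin{equation}\label{eq.det}
\det S_\ph\to0\qquad\text{as }\ph\to\infty .
\end{equation}

The form $S$ is nondegenerate. Indeed, it is nonzero, and if it had rank one, $S(\alpha,\alpha)$ would be the product of the values at $\alpha$ of two nonzero rational forms.

Choose a divergent sequence of elements giving pairwise disjoint copies of $\Sigma\times J$. As $H_2(M;\BZ/2)$ is finite, we may pass to a subsequence for which the tori are homologous mod $2$. Translating by the inverse of the first element, we obtain arbitrarily large $\ph$ for which $\Sigma\cup\ph\Sigma$ bounds a compact region $N$.

The kernel of $H_1(\Sigma)\oplus H_1(\ph\Sigma)\to H_1(N)$ is Lagrangian for the intersection form of $\p N$. It contains no class $(a,0)\neq0$. Otherwise a push-off of $a$ would bound in the complement of $\Sigma$, and $S$ would be degenerate. Likewise it contains no class $(0,b)\neq0$. So it is the graph of an isomorphism of determinant $\pm1$. Through this isomorphism, $S_\ph$ is identified with $S$ or its transpose. Thus $|\det S_\ph|=|\det S|\neq0$, contradicting \eqref{eq.det}. This proves Proposition \ref{prop.nopp}.

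\section{The invariant metric}\label{sec.proof}

\subsection{The non-nilpotent case}

Suppose that the set $U_0$ where $Y$ is not nilpotent is nonempty. On $U_0$, define
$$g_0=\bigl((\tr Y^2)^6+(\tr Y^3)^4\bigr)^{1/18}g .$$
This metric is natural and has finite volume. By Lemma \ref{lem.proper}, no nonempty open subset of $U_0$ has a natural Riemannian metric.

The Jordan type of $Y$ is locally constant on a dense open subset of $U_0$. Every non-nilpotent type determines a timelike line, with one exception: $Y$ is diagonalizable, with a double eigenvalue on a Lorentzian plane. By continuity, on all of $U_0$ we have
$$Y=a\,(3\xi^\flat\otimes\xi^\flat-g_0),$$
with $a$ locally constant and $\xi$ a unit spacelike field, defined up to sign.

Every natural tensor is invariant under the boosts of $\xi^\perp$, since a component of nonzero boost weight would single out a frame. So the symmetric part of $\nabla\xi$ is a multiple of $g_0-\xi^\flat\otimes\xi^\flat$. The equation $\operatorname{div}Y=0$ makes this multiple zero. Thus $\xi$ is a Killing field of $g_0$.

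If $U_0\neq M$, take a path of finite length in $U_0$ tending to $\p U_0$. Along it $\xi$ is bounded, by Section \ref{sec.cartan}. But $g(\xi,\xi)$ is the ratio $g/g_0$, which tends to infinity. So $U_0=M$.

Finally, the curvature of the local quotient by $\xi$ and the twist of $\xi$ are invariant under $\xi$ and have boost-invariant differentials. They are therefore constant, and $g_0$ is locally homogeneous. This proves Theorem \ref{main.thm} in this case.

\subsection{The leaves in the nilpotent case}

Assume from now on that $Y$ is everywhere nilpotent. By Section \ref{sec.frames} and Propositions \ref{prop.rec} and \ref{prop.nopp}, every nonempty open subset of $U$ contains one of the following:
\begin{itemize}
\item a nonempty open set on which \eqref{eq.ads} holds;
\item a wandering disc in the framed set.
\end{itemize}
In the second case, the type is N and $\kappa=w_x=0$ near the disc, by Lemma \ref{lem.wander}. By continuity,
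\begin{equation}\label{eq.global}
\kappa=0\quad\text{and}\quad w_{xx}=0\qquad\text{on all of }U .
\end{equation}

\begin{lemma}\label{lem.leaf}
The flow of $e$ is complete on $U$, and the functions $e(\log\la)$, $e(\log\rho)$ and $e(\log w)$ are bounded.
\end{lemma}

\begin{Pf}
Continue a Walker chart along an integral curve of $e$. By \eqref{eq.global} and \eqref{eq.screen}, the functions $f_1=\la^{1/2}$ and $f_2=w\la^{1/2}$ solve
$$f''+\tfrac12\{x,\tau\}f=0,$$
and the coefficient is bounded. On bounded intervals, $\rho/\la$ is bounded above and below. By \eqref{eq.y}, $y$ is then comparable to $f_1^{-1}f_2^{-5}$ in type N, and to $f_1^{-2}f_2^{-4}$ in type III.

Both $f_1$ and $f_2$ are bounded on bounded intervals, so the curve stays in $U$. As $y$ is bounded, neither function tends to zero in finite time. Riccati comparison bounds $f_1'/f_1$ and $f_2'/f_2$, and \eqref{eq.screen} gives the bound for $\rho$.
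\end{Pf}

\begin{lemma}\label{lem.nonconst}
The function $w_x$ does not vanish identically on $U$.
\end{lemma}

\begin{Pf}
Suppose it does. Then there is a wandering disc $D=\{u\in I,\ |x|\leq r_1\}$ in the framed set, and the type is N. The origin $x_0$ of Section \ref{sec.frames} is defined along the entire leaves through $D$, because $h_x$ is constant on leaves.

For $q\in U$, let the \emph{plaque} $\Pi(q)$ consist of the points reached by flowing along $e$ and then along $\ell$, each for time at most $r$. The frame $(\ell,e)$ has bounded derivatives along the leaves. So for small fixed $r$, the plaques are embedded discs of uniformly bounded geometry. By Lemmas \ref{lem.gen} and \ref{lem.leaf}, $\la$ and $\rho$ vary by a bounded factor on each plaque. The coordinate $x$ ranges over an interval around $x(q)$ of radius comparable to $1/\la(q)$, and its level sets are arcs of generators.

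By Lemma \ref{lem.wander}, after moving $D$ slightly, $\la\to0$ along the generator $\gamma_u$ through $(u,0)$ for almost every $u$. Choose $\tau_0$ and a set $I'\subset I$ of positive measure such that $\la$ is very small on $\gamma_u([\tau_0,\infty))$ for $u\in I'$. Shrink $r_1$ so that the generators through $(u,x)\in D$ all cross $\Pi(\gamma_u(\tau_0))$. They then cross $\Pi(\gamma_u(\tau))$ for all $\tau\geq\tau_0$, in the strip $|x|\leq r_1$.

For large $j$ and $u\in I'$, let $\Pi_u$ be the plaque at the first point of $\gamma_u$ after $\tau_0$ where $\la=2^{-j}$. On it, $\rho\gtrsim2^{j/2}$ by \eqref{eq.y}. The distance between nearby leaves is comparable to $\rho\,du$. So the union of the $\Pi_u$, counted with multiplicity, has volume $\gtrsim2^{j/2}$.

This multiplicity is bounded independently of $j$. Suppose several $\Pi_u$ share a point. They then lie in one plaque of bounded size. Their coordinates $x-x_0(u)$ have the same zero, since the origin is natural. The ratios of these coordinates are bounded, since all have $\la$ comparable to $2^{-j}$. In any one of these coordinates, the strips $|x|\leq r_1$ have width bounded below and lie in a bounded interval. They are pairwise disjoint, because $D$ is wandering. So their number is bounded.

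We conclude that $\vol M\gtrsim2^{j/2}$ for all large $j$, which is absurd.
\end{Pf}

\subsection{End of the proof of Theorem \ref{main.thm}}

The open set $\Omega=\{w_x\neq0\}\subset U$ is nonempty, by Lemma \ref{lem.nonconst}. On it the natural metric is
$$g_0=(w_x/w)^2g_W=\bigl(e(\log w)\bigr)^2g .$$
Write $g=\la_0^2g_0$. By Lemma \ref{lem.leaf}, $\la_0$ is bounded below, so $g_0$ has finite volume. By Lemma \ref{lem.proper}, no nonempty open subset of $\Omega$ has a natural frame. So the type is N, $\zeta+\pi=0$, and every natural function on $\Omega$ is constant on leaves.

Translate $x$ so that $w$ is proportional to $x>0$ on each leaf. Then $\La=1/x$, and $\psi$ is proportional to $x^{-2}$. In \eqref{eq.nu}, $h$ is affine in $x$ and $\nu$ is constant on leaves. This forces $\nu=0$ and $h_x=0$. Choose $u$ so that $h=0$. Then $\nu=0$ says that $\psi/\La^2$ is constant, so $c$ is a constant multiple of $x^{-5}$. Hence
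$$Q=a\,x^{-2}+q_2(u)\,x^2+q_1(u)\,x+q_0(u),\qquad a\neq0\text{ constant}.$$
The trace-free Schouten tensor of $g_0=x^{-2}g_W$ is $-\frac12(Q_{xx}-Q_x/x)\,du^2$. This is a constant multiple of $(8a-q_1x^3)\,k\otimes k$. The coefficient is a natural function, so $q_1=0$. A translation of $v$ removes $q_0$. The substitution
$$(u,x,v)\mapsto\bigl(f(u),\ \sqrt{f'}\,x,\ v-f''x^2/4f'\bigr)$$
replaces $q_2$ by $f'^2\,q_2\circ f-\frac12\{f,u\}$, which vanishes for suitable $f$. So locally
$$g_0=x^{-2}\bigl(dx^2+2\,du\,dv+a\,x^{-2}du^2\bigr).$$
This metric is locally homogeneous. Besides $K$, which is a constant multiple of $\p_v$, it has the Killing fields
$$X_1=\p_u,\qquad X_2=u\p_u+\tfrac12x\p_x,\qquad X_3=u^2\p_u+ux\p_x-\tfrac12x^2\p_v .$$
These extend along paths in $\Omega$, and they satisfy
\begin{equation}\label{eq.casimir}
g(X_2,X_2)-g(X_1,X_3)=\tfrac34\la_0^2 .
\end{equation}

Take a path of finite length in $\Omega$ converging to $z\in M$. By Section \ref{sec.cartan} and \eqref{eq.casimir}, $\la_0^2$ and its differential converge along it. Since $\la_0$ is bounded below, $g_0$ and its connection converge too. By \eqref{eq.nablak}, $k$ satisfies the linear equation $\nabla k=\pm{*k}$, so $K$ has a nonzero limit. Thus $y=|K|^2/\la_0^5$ has a positive limit, and $z\in U$. Moreover $|e(\log w)|=1/\la_0$ has a positive limit, so $z\in\Omega$.

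Hence $\Omega=M$. The tensor $Y$ vanishes nowhere, and $g_0$ is a locally homogeneous metric invariant under all conformal transformations. This completes the proof of Theorem \ref{main.thm}.

\section{The example of class $C^{1,1/3}$}\label{sec.example}

We prove Theorem \ref{example.thm} by attaching null tori at the two ends of a Sol geometry. The coordinate change is of the kind used to extend a metric across a horizon.

\subsection{The construction}

Take $A\in\mathrm{SL}(2,\BZ)$ with eigenvalues $e^{-a}$ and $e^{a}$, where $a>0$. Let $x_1,x_2$ be the corresponding linear coordinates on ${\bf T}^2$. On ${\bf T}^2\times\BR$, put
\begin{gather*}
g=-ds^2+e^{2s}dx_1^2+e^{-2s}dx_2^2,\\
\ph(x_1,x_2,s)=(e^{-a}x_1,\ e^{a}x_2,\ s+a).
\end{gather*}
Then $\ph$ is an isometry of $g$. Define two diffeomorphisms onto ${\bf T}^2\times(0,\infty)$, with coordinates $(X_1,X_2,r)$, by
$$\Psi_+=(x_1,\ x_2-e^{s},\ e^{-3s}),\qquad\Psi_-=(x_1-e^{-s},\ x_2,\ e^{3s}).$$
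Direct substitution gives $e^{\mp2s}g=\Psi_\pm^*g_\pm$, where
\begin{align*}
g_+&=dX_1^2-\tfrac23\,dX_2\,dr+|r|^{4/3}dX_2^2,\\
g_-&=dX_2^2-\tfrac23\,dX_1\,dr+|r|^{4/3}dX_1^2 .
\end{align*}
These are Lorentzian metrics of class $C^{1,1/3}$ on all of ${\bf T}^2\times\BR$. Both are invariant under $-\mathrm{Id}$. The map $\Psi_\pm$ conjugates $\ph$ to the linear map
$$\ph_\pm(X_1,X_2,r)=(e^{-a}X_1,\ e^{a}X_2,\ e^{\mp3a}r),$$
which is a homothety of $g_\pm$ and commutes with $-\mathrm{Id}$.

Take two copies of $({\bf T}^2\times\BR,g)$, together with the manifolds $B_\pm=({\bf T}^2\times\BR,g_\pm)$. Identify the first copy with $\{r>0\}\subset B_\pm$ by $\Psi_\pm$. Identify the second with $\{r<0\}\subset B_\pm$ by $-\Psi_\pm$. The result is a real-analytic torus bundle over the circle, with monodromy $(-\mathrm{Id})^2=\mathrm{Id}$. It is therefore a three-torus.

The conformal classes agree on the overlaps, and a partition of unity gives a global metric of class $C^{1,1/3}$. Its conformal class is real-analytic outside the two tori $\{r=0\}$. The maps $\ph$ and $\ph_\pm$ fit together to form a real-analytic conformal diffeomorphism.

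\subsection{Essentiality and non-flatness}

The origin of $B_+$ is a fixed point with Jacobian determinant $e^{-3a}\neq1$. So the diffeomorphism preserves no continuous metric.

The metric $g$ has $\Ric=-2\,ds^2$ and constant scalar curvature. Its Cotton tensor has the component
$$(\nabla_{\p_1}\Ric)(\p_s,\p_1)-(\nabla_{\p_s}\Ric)(\p_1,\p_1)=2e^{2s}\neq0 .$$
Every nonempty open set meets one of the two copies of $({\bf T}^2\times\BR,g)$, so no such set is flat. This proves Theorem \ref{example.thm}.

\end{document}
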